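# The center of a higher-rank skein algebra at a root of unity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the center and the PI degree of the $SL_n$-skein algebra of every surface of negative Euler characteristic, closed or punctured, at every root of unity with $q^2\neq1$. This gives the unicity theorem in all ranks. The same results hold for every simple simply connected group, apart from finitely many roots of unity. We deduce that at generic $q$ the skein algebra of a closed surface of genus at least two has no zero divisors. The method extends Tanisaki's computation of the center of a quantum group at an even root of unity.

## 1. Introduction

Let $G$ be a simple simply connected complex group, with maximal torus $T$, Weyl group $W$, weight lattice $P$ and root lattice $Q$. Short roots have $(\alpha,\alpha)=2$ and long roots have $(\alpha,\alpha)=2d$. Fix a positive integer $D$ with $D(P,P)\subset\mathbb Z$. Put $R=\mathbb C[v^{\pm1}]$ and $q^x=v^{Dx}$.

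Let $\Sigma=\Sigma_{g,p}$ be the oriented surface of genus $g$ with $p$ punctures. The skein algebra $\mathrm{Sk}_\xi(\Sigma)$ is spanned by ribbon graphs in $\Sigma\times[0,1]$, colored by tilting modules of Lusztig's quantum group at $v=\xi$, modulo the Reshetikhin–Turaev relations. Any ribbon structure may be used. For $SL_n$ this is the skein algebra of webs [CKM, E]. When $[n]_q!\ne0$ it is also Sikora's skein algebra [Po].

### Previous results

- For $SL_2$, Bonahon and Wong [BW] found the Frobenius central elements. Frohman, Kania-Bartoszyńska and Lê determined the center, proved the unicity conjecture and computed the PI degree [FKL1, FKL2].
- For $SL_n$, central elements were constructed by Bonahon–Higgins [BH] and Kim–Lê–Wang [KLW]. They conjecture that the center is generated by the peripheral skeins and the central elements in the image of Frobenius ([BH, Conjecture 16], as modified in [KLW]). Kim and Wang [KW] proved this for $SL_3$ on punctured surfaces and computed the degree. They leave open $n\geq4$ and closed surfaces, where the required web coordinates are not known.
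- Centers of related algebras are known. At odd order, with restrictions on $G$, Ganev–Jordan–Safronov [GaJS] treat the quantum Hamiltonian reduction attached to a closed surface. Also at odd order, Baseilhac–Faitg–Roche [BFR2] treat graph algebras and their small quantum group invariants, which are larger than the skein algebra. Karuo–Wang [KaW] treat stated $SL_n$-skein algebras.
- At generic $q$, the skein algebra is known to be a domain for $SL_2$ [PS], and for all $G$ on punctured surfaces [BFR1].

### Results

Let $\xi$ be a root of unity. Let $\ell$ be the order of $q^2$ and $\ell_\alpha$ the order of $q^{(\alpha,\alpha)}$. As in [T], assume $\ell>d$.

The vectors $\ell_\alpha\alpha$ form a root system, with root and weight lattices $Q^*\subset P^*\subset P$. Let $G^*$ be its simply connected group, $T^*$ the maximal torus of $G^*$, and $H$ the adjoint group. Put
$$P^\flat=\{\lambda\in P: q^{2(\lambda,\mu)}=1\text{ for all }\mu\in P\}.$$
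Then $Q^*\subset P^\flat\subset P^*$ and $P^\flat\cap Q=Q^*$. Let $G^\flat=G^*/Z^\flat$ be the group with character lattice $P^\flat$. Set
$$s=\prod_{\alpha>0}\ell_\alpha,\qquad \tau=|P/P^*|,\qquad m=|P^*/P^\flat|.$$

Proposition 3.1 gives a meaning in $\mathrm{Sk}_\xi(\Sigma)$ to graphs colored by arbitrary finite-dimensional modules. If $\Sigma$ is closed, we draw them in the complement of a disc.

A graph with homogeneous Frobenius pullbacks as colors has a class in $H_1(\Sigma;P^*/Q^*)$. The intersection form and $q^{2(\cdot,\cdot)}$ pair this group with $H_1(\Sigma;P/Q)$. Let $Z_{\rm Fr}$ be the span of those graphs whose class lies in the kernel of the pairing.

Loops around the punctures give a map from $Z_\partial=(\mathbb C[P]^W)^{\otimes p}$ to the center. It sends $Z_\partial^*=(\mathbb C[P^*]^W)^{\otimes p}$ into $Z_{\rm Fr}$.

**Theorem A.** *Suppose $2g-2+p>0$ and $\ell>d$. If $p=0$ and $G$ is not of type A, exclude a further finite set of $\xi$, independent of $g$. Let $S=\mathrm{Sk}_\xi(\Sigma)$.*

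1. *$S$ is prime and is a finite module over $Z_{\rm Fr}$. The algebra $Z_{\rm Fr}$ is the coordinate ring of $X/(Z^\flat)^{2g}$, where $X$ is the $G^*$-character variety of $\Sigma$.*
2. *The center of $S$ is a normal domain, and multiplication gives an isomorphism*
$$Z_{\rm Fr}\otimes_{Z_\partial^*}Z_\partial\xrightarrow{\ \sim\ }Z(S).$$
3. *The PI degree of $S$ is $m^g s^{2g-2+p}\tau^{g-1}$.*

The general unicity theorem of [FKL1] applies to any prime affine algebra that is finite over its center. Hence each point of a dense open subset of $\operatorname{MaxSpec}Z(S)$ is the central character of exactly one irreducible representation. Its dimension is given by (3).

For $SL_n$, with $D=n$, the only restriction is $q^2\ne1$. In this case (2) proves the conjecture above, and the degree is
$$\operatorname{ord}(\xi^{2\ell})^{\,g}\;\ell^{\,(g-1)(n^2-1)+pn(n-1)/2}.$$
This agrees with [FKL2] for $n=2$ and with [KW] for $n=3$, $p>0$.

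**Theorem B.** *For every $G$ and every $g\ge2$, the skein algebra of the closed surface of genus $g$ over $\mathbb C(v)$ is a domain.*

Corollary 6.2 also proves a conjecture of [BFR2] on the degree of graph algebras. We do not determine the Azumaya locus, and at roots of unity we prove that $S$ is prime, not that it is a domain.

### Method

Following [DKP], Tanisaki [T] proves $Z=Z_{\rm Fr}\otimes_{Z_{\rm Fr}\cap Z_{\rm Har}}Z_{\rm Har}$ for a quantum group in three steps. He cuts the Frobenius image down to its central part, which is a ring of invariants of a finite group. He proves that the fiber product is normal. He then counts degrees to show that it has the right fraction field.

We follow this plan, with one Harish-Chandra center for each puncture. No web basis is needed. Closed surfaces require a further homological argument, given in §§7–8.

## 2. Background

Let $\mathcal C$ be the braided category of integrable modules over Lusztig's modified quantum group, over $R$ or an $R$-algebra. Let $\mathcal C_0$ consist of the objects with weights in $Q$. Write $X^U=\operatorname{Hom}_{\mathcal C}(\mathbf 1,X)$, and write $|x|$ for the weight of $x$. We use the following known facts.

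**Braiding** [L, Ch. 32]. The vector $c(x\otimes y)$ is $q^{(|x|,|y|)}y\otimes x$ plus terms in which a nonzero sum of positive roots is transferred between $x$ and $y$. The transfer is always in the same direction. For $c^{-1}$ it is in the opposite direction.

**Good modules** [L, Chs. 27, 29], [APW, Pa, RH]. A module is *good* if it has an ascending filtration by dual Weyl modules $\nabla(\lambda)$. Tensor products of good modules are good. Higher Ext groups from a tilting module to a good module vanish. Invariants of a good module over $R$ commute with specialization. The space $\mathcal O$ of matrix coefficients is good for $G\times G$, with sections $\nabla(\lambda^*)\boxtimes\nabla(\lambda)$.

**The algebra $\mathcal O$.** The coend $\mathcal O=\int^VV^*\otimes V$ is a Hopf algebra in $\mathcal C_0$ with invertible antipode. Let $\varepsilon$ be its counit and $I=\ker\varepsilon$. The subalgebra $\mathcal O^U$ is central and is spanned by quantum traces. Over $\mathbb C$, characters identify it with $\mathbb C[P]^W$.

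Let $U^{\rm ev}$ be the even part of the De Concini–Procesi form, denoted ${}^eU$ in [T]. It has a PBW basis $E^{\mathbf r}k_{2\lambda}F^{\mathbf r'}$, with $\lambda\in P$. Here the $F_\beta$ are the antipodes of the usual negative root vectors, so that $\Delta_U(x)=x\otimes1+k_{\alpha_i}\otimes x$ for $x=E_i,F_i$. When $\ell>d$, it is generated by the $E_i,F_i,k_{2\lambda}$.

The Drinfeld map embeds $\mathcal O$ in $U^{\rm ev}$ as an ad-stable left coideal subalgebra. The image contains $k_{-2\lambda}$ for dominant $\lambda$, and
$$U^{\rm ev}=\mathcal O[k_{-2\lambda}^{-1}]\qquad(\lambda\text{ regular dominant}).\tag{2.1}$$
Over $\mathbb C(v)$ see [JL]. The perfect pairing $\omega$ of [T, §§2.12–2.13] gives these statements over $R$ and at every specialization; see also [BR, §2]. The resulting action of $\mathcal O$ on an object of $\mathcal C$ is given by encircling.

**Frobenius** [L, Chs. 33, 35]. The Frobenius pullbacks form a semisimple tensor subcategory $\mathcal C^*\subset\mathcal C$, graded by $P^*/Q^*$. Its simple objects have the characters of the simple $G^*$-modules. If either factor is in $\mathcal C^*$, the braiding is just $q^{(\cdot,\cdot)}$ times the flip. The degree zero part $\mathcal E$ consists of all objects of $\mathcal C$ with weights in $Q^*$.

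Let $\mathcal O^*\subset\mathcal O$ be the span of the matrix coefficients of $\mathcal C^*$. Let $\mathcal O^\flat$ be its part with degrees in $P^\flat/Q^*$. Take $\lambda\in P^\flat$ in (2.1). By [T, Propositions 4.1–4.2], $\mathcal O^*[k_{-2\lambda}^{-1}]$ is spanned by the monomials in
$$E_\beta^{\ell_\beta},\quad F_\beta^{\ell_\beta},\quad k_{2\mu}\quad(\mu\in P^*).\tag{2.2}$$
The same holds for $\mathcal O^\flat$ with $\mu\in P^\flat$.

**Graph algebras** [BBJ, GuJS, BFR1]. Present $\Sigma_{g,b+1}$ as a disc with $k=2g+b$ bands. Mark an interval, the *gate*, on the outer boundary.

The graph algebra $A=A_{g,b}$ has one copy of $\mathcal O$ for each band. Each copy has two legs, $V^*$ and $V$, and the $2k$ legs are tensored in the order in which they meet the disc. The product is stacking: shuffle the legs of the two factors, the first passing over the second, and then multiply band by band.

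Cutting the bands turns a colored graph with ends at the gate into an isotopy-invariant morphism to $A$. This has the following standard consequences.

- **(A1)** The loops through the bands give algebra maps $\mathcal O\to A$, whose product is an isomorphism $\mathcal O^{\otimes k}\to A$. Boundary connected sum corresponds to braided tensor product. Thus $A=A_{1,0}^{\otimes g}\otimes\mathcal O^{\otimes b}$.
- **(A2)** The outer boundary loop gives an algebra map $\mu:\mathcal O\to A$, with $\mu(h)a=\sum(h_{(1)}\triangleright a)\mu(h_{(2)})$ for the coproduct $\Delta_U$. For a boundary connected sum, $\mu=(\mu'\otimes\mu'')\Delta_{\mathcal O}$.
- **(A3)** The algebra $A_{1,0}$ acts on $\mathcal O$, the module of the solid torus. The longitude copy of $\mathcal O$ acts by left multiplication. The meridian copy acts by $f\cdot y=\sum\langle f,y_{(1)}\rangle y_{(2)}$, where $\langle\,,\rangle$ is the Hopf pairing given by encircling. The boundary loop bounds a disc, so $\mu(f)\cdot1=\varepsilon(f)1$.

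**Surface groups** [HSS, Li]. For $g\geq2$ and $G$ simply connected, the fiber over $1$ of the product of commutators $G^{2g}\to G$ is a normal irreducible complete intersection of codimension $\dim G$.

## 3. Skein algebras as invariants

**Proposition 3.1.** *Over $\mathbb C$ at any $\xi$, and over $\mathbb C(v)$, we have*
$$\mathrm{Sk}(\Sigma_{g,b+1})=A_{g,b}^U.$$
*The algebra $\mathrm{Sk}(\Sigma_{g,0})$ is the cokernel of*
$$(A_{g,0}\otimes\mathcal O)^U\to A_{g,0}^U,\qquad a\otimes f\mapsto a\mu(f)-a\varepsilon(f).$$

*Proof.* By excision [Co], the skein module of a disc with bands is the coend, over tilting colors $V_1,\dots,V_k$ of the bands, of the invariants in the tensor product of the $2k$ legs. For tilting $X_1,X_2$ we have
$$\int^{V\text{ tilting}}\operatorname{Hom}(X_1,V^*)\otimes\operatorname{Hom}(X_2,V)=\operatorname{Hom}(X_1\otimes X_2,\mathbf 1)=\operatorname{Hom}(X_1\boxtimes X_2,\mathcal O).$$
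So the skein module is $\Theta(\mathcal O^{\boxtimes k})$, where for a module $N$ over quantum $G^{2k}$ we put
$$\Theta(N)=\int^{X_j\text{ tilting}}(X_1\otimes\dots\otimes X_{2k})^U\otimes\operatorname{Hom}(X_1\boxtimes\dots\boxtimes X_{2k},N).$$

Consider the natural map from $\Theta(N)$ to the diagonal invariants $N^U$. It is bijective for tilting $N$, by Yoneda's lemma. Both sides commute with filtered colimits and are right exact on short exact sequences of good modules.

A finite-dimensional good module is a quotient of a tilting module with good kernel. Applying this twice shows that $\Theta(N)=N^U$ for every good $N$. Both products are given by stacking, so the first assertion follows.

Filling in the disc imposes the relations that slide a strand across it. Pull the strand to the gate at the bottom level. The relations become the images of $(A\otimes V^*\otimes V)^U$, for tilting $V$, under the displayed map. These spaces span $(A\otimes\mathcal O)^U$, by the first assertion with one more band. ∎

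## 4. The Frobenius center of the graph algebra

Fix $\xi$ with $\ell>d$. We first remove the signs that occur at even order, using Sevostyanov's twist as in [LTV].

Choose a bicharacter $\sigma$ of $Q$ such that
$$q^{(\lambda,\beta)}\sigma(\lambda,\beta)=\sigma(\beta,\lambda)\qquad(\lambda\in Q^*,\ \beta\in Q).$$
For example, take $\sigma(\alpha_i,\alpha_j)=q^{(\alpha_i,\alpha_j)}$ for $i<j$ and $1$ otherwise. If $q$ has odd order, take $\sigma=1$.

Use $\sigma$ as the monoidal structure of the forgetful functor $\mathcal C_0\to\mathrm{Vect}$. **At a root of unity, algebras and modules in $\mathcal C_0$ are regarded as ordinary algebras and modules through this functor.** Concretely, the product $xy$ is replaced by $\sigma(|x|,|y|)xy$. This does not change $A^U$. It turns the braiding with an object of $\mathcal E$ into the flip.

Put
$$Z_0=(\mathcal O^\flat)^{\otimes2g}\otimes(\mathcal O^*)^{\otimes b}\subset A,\qquad Y=(G^\flat)^{2g}\times(G^*)^b.$$
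Let $\bar\mu:Y\to G^*$ be the outer boundary word. It is well defined because commutators lift canonically to $G^*$.

**Lemma 4.1.** *There are compatible identifications $\mathcal E=\operatorname{Rep}H$ and $\mathcal O^*=\mathbb C[G^*]$, the second one of Hopf algebras. The algebra $Z_0=\mathbb C[Y]$ is central in $A$, and $\mu|_{\mathcal O^*}=\bar\mu^*$. There is a central $z_0\in G^*$ such that the quantum trace of each $V\in\mathcal C^*$ is the function $x\mapsto\operatorname{tr}_V(z_0x)$.*

*Proof.* The quadratic form $\lambda\mapsto q^{-(\lambda,\lambda)}$ descends to $P^*/Q^*$. Let $\mathcal P$ be the pointed braided category with this form, and put
$$\widetilde{\mathcal C}=\bigoplus_{\gamma\in P^*/Q^*}\mathcal C^*_\gamma\boxtimes\mathcal P_\gamma .$$
Weight decomposition is a faithful braided functor from $\widetilde{\mathcal C}$ to the pointed category on $P^*$ with trivial form, which is $\operatorname{Rep}T^*$. Hence $\widetilde{\mathcal C}$ is Tannakian.

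Its group is reductive, by semisimplicity. It is connected, since no nontrivial simple object generates a finite tensor subcategory. It has maximal torus $T^*$ and the irreducible characters of $G^*$. So it is $G^*$, and $\mathcal E=\operatorname{Rep}H$.

Passing to $\widetilde{\mathcal C}$ does not change $V^*\otimes V$. It multiplies the value of a tangle by a scalar depending only on the degrees of the colors. Thus $\mathcal O^*=\mathbb C[G^*]$ as objects with counit. The product, coproduct, moment map and traces are the classical ones up to such scalars.

The counit axioms force the scalars for the product and coproduct to be $1$. Quantum traces are multiplicative, so their scalars form a character $z_0$ of $P^*/Q^*$. In genus one, (A3) gives $\mu(f)(1,1)=\varepsilon(\mu(f)\cdot1)=f(1)$, so the scalars for $\mu$ are $1$. The formula for $\mu$ in general follows from (A2).

Finally, changing a crossing between a Frobenius color of degree $\lambda$ and a color of degree $\lambda'\in P/Q$ multiplies by $q^{\pm2(\lambda,\lambda')}$. This factor is $1$ if $\lambda\in P^\flat$. For a loop around an inner puncture the factors cancel, because its algebraic intersection numbers vanish. Hence $Z_0$ is central. ∎

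Subscripts such as $\mathcal O_t$ and $A_x$ will denote fibers at points $t\in G^*$ and $x\in Y$. Let $L$ and $L^\flat$ be the quotients of $\mathcal O$ by the ideals generated by $I\cap\mathcal O^*$ and $I\cap\mathcal O^\flat$. They are Hopf algebras in $\mathcal C_0$.

**Lemma 4.2.**

1. *$\mathcal O$ is projective of rank $s^2\tau$ over $\mathcal O^*$.*
2. *$\dim L^\flat=ms^2\tau$, and the Hopf pairing descends to a nondegenerate pairing on $L^\flat$.*
3. *For some $t\in G^*$ with $Q$-graded maximal ideal, $\mathcal O_t$ is a product of $\tau$ graded algebras $\operatorname{End}(V)$, each $V$ being $Q$-graded of dimension $s$.*

*Proof.* (1) By (2.1), (2.2) and the PBW basis, $\mathcal O$ is free of this rank over a nonempty open set $\Omega\subset G^*$.

The bijection $x\otimes y\mapsto\sum xy_{(1)}\otimes y_{(2)}$ of $\mathcal O\otimes\mathcal O$ is semilinear for the map $(t,t')\mapsto(t,tt')$. Take its fiber at $t\in\Omega$ in the first variable. This shows that the sheaf $\mathcal O_t\otimes\mathcal O$ on $G^*$ is isomorphic to its translate by $t$. So $\mathcal O$ is locally free of the same rank on each $t^{-1}\Omega$. These sets cover $G^*$.

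(2) The algebra $L^\flat$ has a basis of PBW monomials with exponents less than $\ell_\beta$ and with $\lambda\in P/P^\flat$. The characters $q^{2(\lambda,\cdot)}$ of $P$ are distinct for these $\lambda$. By the PBW theorem for the modified quantum group, the monomials are linearly independent as operators on $\mathcal C$.

Colors with degree in $P^\flat/Q^*$ have trivial double braiding with everything. So the pairing descends to $L^\flat$ in both variables. By the previous paragraph its left kernel there is zero.

(3) For a character $\chi$ of $2P$, let $V_\chi$ be the baby Verma module of highest weight $\chi$. It is $Q$-graded of dimension $s$, and $E_\beta^{\ell_\beta}$ and $F_\beta^{\ell_\beta}$ act by zero.

For generic $\chi$, only the highest weight line is killed by all the $E_i$; compare [DK, §3]. Indeed, the leading coefficient in $\chi$ of the Shapovalov form is the Drinfeld pairing, which is nondegenerate on monomials with exponents less than $\ell_\beta$. Twisting by $\sigma$ preserves this property. The generic $V_\chi$ are therefore simple and pairwise nonisomorphic.

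A generic character of $2P^*$ has $\tau$ extensions to $2P$, all generic. They give $\tau$ simple modules of one fiber $\mathcal O_t$. Since $\dim\mathcal O_t=s^2\tau$, the claim follows. ∎

By (A1), $A$ is a finite projective $Z_0$-module. Put
$$e=(ms^2\tau)^gs^b.$$

**Lemma 4.3.** *At $x=(1,\dots,1;t,\dots,t)\in Y$, with $t$ as in Lemma 4.2(3), we have $A_x\cong\operatorname{Mat}_e(\mathbb C)^{\times\tau^b}$.*

*Proof.* By (A3), the fiber of $A_{1,0}$ at $(1,1)$ acts on $L^\flat$. The nondegenerate pairing identifies this fiber, as a vector space, with $L^\flat\otimes(L^\flat)^*=\operatorname{End}(L^\flat)$. Under this identification the action map is convolution with the identity,
$$\psi\longmapsto\Big(y\mapsto\sum\psi(y_{(1)})y_{(2)}\Big).$$
Convolution with the antipode is its inverse. So this fiber is the graded algebra $\operatorname{End}(L^\flat)$.

As a $Q^{g+b}$-graded space, $A_x=\operatorname{End}(L^\flat)^{\otimes g}\otimes\mathcal O_t^{\otimes b}$. Filter it by $\pm\sum_jj\operatorname{ht}|a_j|$, where $a_j$ is the $j$-th tensor factor. For the appropriate sign, all nonleading terms of the braidings lower the filtration.

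The associated graded algebra is then a bicharacter twist of the ordinary tensor product. Such a twist does not change the isomorphism type of the endomorphism algebra of a graded space. So $\operatorname{gr}A_x$ has the stated form. Semisimple algebras are rigid, hence $A_x\cong\operatorname{gr}A_x$. ∎

For a finite locally free algebra, the semisimple fibers occur on an open set, and their geometric isomorphism type is locally constant there. Thus Lemmas 4.2(3) and 4.3 also describe the geometric generic fibers. The use of the fiber at the trivial representation follows [GaJS].

For $X\in\mathcal C_0$, let $X^{\mathcal E}$ be its largest subobject in $\mathcal E$. Then $X^U=(X^{\mathcal E})^H$. Moreover,
$$X^{\mathcal E}=\{x\in X:I\triangleright x=0\}.\tag{4.1}$$
Indeed, the right side is a subobject because $I$ is ad-stable. Its weights lie in $Q\cap P^\flat=Q^*$ because it is fixed by the $k_{-2\lambda}$. Conversely, $U^{\rm ev}$ acts on objects of $\mathcal E$ by its counit.

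**Lemma 4.4.** *$A^{\mathcal E}$ is the centralizer of $\mu(\mathcal O)$ in $A$.*

*Proof.* Both spaces are graded, so let $a$ be homogeneous. Invert the nonzero element $\mu(k_{-2\lambda})\in Z_0$, for a regular dominant $\lambda\in P^\flat$. Then $\mu$ and (A2) extend to $U^{\rm ev}$.

The element $a$ commutes with all the $\mu(k_{2\lambda'})$ exactly when $|a|\in Q^*$. Assume this. For $x=E_i,F_i$, in the untwisted product,
$$\mu(x)a-q^{(\alpha_i,|a|)}a\mu(x)=x\triangleright a.$$
By the choice of $\sigma$, the left side is a nonzero scalar times the twisted commutator. Now apply (4.1). ∎

At odd order, Lemma 4.4 and its combination with the double centralizer theorem are due to [BR, BFR2].

## 5. Normality of the fiber product

Let $p=b+1$ and $k=2g+b\ge2$. The map $Z_\partial^*\to Z_0$ is dual to a map $\nu:Y\to(T^*/W)^p$. By Lemma 4.1, $\nu$ records the classes of the $p$ boundary monodromies, each multiplied by $z_0$.

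**Proposition 5.1.** *The map $\bar\mu$ is dominant. The scheme*
$$\widetilde Y=Y\times_{(T^*/W)^p}(T/W)^p$$
*is normal and irreducible. It is finite flat of degree $\tau^p$ over $Y$.*

*Proof.* The last assertion holds because $T/W\to T^*/W$ is a finite map of affine spaces of degree $\tau$.

*Step 1: $\nu$ is smooth outside codimension two.* Let $\mathfrak h=\operatorname{Lie}H$. Consider the pairs $(x,[u])\in Y\times\mathbb P(\mathfrak h)$ such that $x$ centralizes $u$. Stratify the nonzero $u$ by Jordan class.

A class has dimension $o+z$, where $o$ is the orbit dimension and $z$ is the dimension of the center of the centralizer of the semisimple part. Here $o\ge\max(2,2z)$. The corresponding pairs form a set of dimension $o+z-1+k(\dim H-o)$. Its image in $Y$ has codimension at least $(k-1)o-z+1\geq2$. So outside codimension two, $x$ has finite centralizer.

At such an $x$, Poincaré duality gives $H^2(\Sigma,\partial\Sigma;\mathfrak h)=0$. Hence the restriction map
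$$H^1(\Sigma;\mathfrak h)\to\bigoplus_jH^1(\partial_j\Sigma;\mathfrak h)$$
is surjective. In particular, each boundary monodromy map $Y\to G^*$ is smooth at $x$, and $\bar\mu$ is dominant.

By [St], the irregular elements of $G^*$ have codimension three, and $G^*\to T^*/W$ is smooth at regular elements. So, after removing a further set of codimension at least three, all boundary monodromies are regular. The surjection above then shows that $\nu$ is smooth.

*Step 2: normality.* Put $\widehat Y=Y\times_{(T^*/W)^p}T^p$. It is finite flat over the smooth variety $Y$, so it is Cohen–Macaulay. By Step 1 it is smooth over $T^p$ outside codimension two. It is therefore normal, by Serre's criterion.

*Step 3: irreducibility.* The group $\Gamma=(\ker(T\to T^*)\rtimes W)^p$ acts on $\widehat Y$ with quotient $Y$. It permutes the components transitively, and the components are disjoint. Let $\Gamma'$ be the stabilizer of a component $Y'$. Then $Y'/\Gamma'=Y$, and $Y'\to T^p$ is dominant.

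Since $G^*$ is simply connected, $\Gamma$ is a quotient of a product of copies of its affine Weyl group. So $\Gamma$ is generated by reflections $r$, each fixing pointwise a nonempty divisor $\{f=0\}\subset T^p$.

Suppose $f$ has no zero on $Y'$. Then $\prod_{\gamma\in\Gamma'}\gamma f$ is a unit on the semisimple group $Y$, and so is constant. By dominance it is constant on $T^p$. This makes $f$ a unit on $T^p$, a contradiction.

Thus $r$ fixes a point of $Y'$, and so $r\in\Gamma'$. Hence $\Gamma'=\Gamma$ and $\widehat Y$ is irreducible. Finally, $\widetilde Y=\widehat Y/W^p$. ∎

## 6. Punctured surfaces

The next lemma combines descent with the final step of Tanisaki's argument.

**Lemma 6.1.** *Let $\widetilde V\to V$ be a finite flat equivariant map of normal irreducible affine $H$-varieties. Suppose $V$ has a closed orbit with trivial stabilizer. Let $B$ be an $H$-equivariant $\mathbb C[\widetilde V]$-algebra that is finite and torsion-free over $\mathbb C[V]$. Suppose $B\otimes_{\mathbb C[V]}\mathbb C(V)$ is central simple of degree $n$ over $\mathbb C(\widetilde V)$.*

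*Then $B^H$ is prime of PI degree $n$, is finite over $\mathbb C[V]^H$, and has center $\mathbb C[\widetilde V]^H$.*

*Proof.* Finiteness is Hilbert's theorem. By Luna's slice theorem, $V\to V/\!/H$ is a principal bundle over a dense open set. Descent gives
$$B^H\otimes_{\mathbb C[V]^H}\mathbb C(V)=B\otimes_{\mathbb C[V]}\mathbb C(V),$$
and similarly for $\mathbb C[\widetilde V]$.

Hence $B^H\otimes_{\mathbb C[V]^H}\operatorname{Frac}\mathbb C[V]^H$ is central simple of degree $n$ over $\operatorname{Frac}\mathbb C[\widetilde V]^H$. Since $B^H$ is torsion-free, it is prime. Its center lies in this fraction field and is finite over the normal domain $\mathbb C[\widetilde V]^H$. So the two are equal. ∎

*Proof of Theorem A for $p\ge1$.* Let $K=\mathbb C(Y)$. By Proposition 5.1, $K_2=K\otimes_{Z_\partial^*}Z_\partial$ is a field of degree $\tau^p$ over $K$. The $b$ inner punctures generate a subfield $K_1$ of degree $\tau^b$.

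Closed loops around the inner punctures are central in $A$. By Lemma 4.3, the algebra $A_K=A\otimes_{Z_0}K$ is semisimple, with center of dimension $\tau^b$. Its center is therefore $K_1$, and $A_K$ is central simple of degree $e$ over $K_1$.

In the same way, Lemma 4.2 and the dominance of $\bar\mu$ show that
$$K_1\otimes_{\mathcal O^*}\mathcal O\ \text{ is central simple of degree $s$ over }K_2.\tag{6.1}$$
This algebra embeds in $A_K$ by $\mu$. By Lemma 4.4, its centralizer is $A^{\mathcal E}\otimes_{Z_0}K$. By the double centralizer theorem, the centralizer is simple with center $K_2$ and has dimension $e^2/(s^2\tau)$ over $K_1$. Its degree is
$$e/(s\tau)=m^gs^{2g-2+p}\tau^{g-1}.$$

A tuple generating a Zariski dense subgroup has a closed $H$-orbit in $Y$ with trivial stabilizer. Apply Lemma 6.1 to $\widetilde Y\to Y$ and $B=A^{\mathcal E}$. We have $B^H=S$ by Proposition 3.1.

The kernel of the homological pairing in §1 is $(P^\flat/Q^*)^{2g}\times(P^*/Q^*)^b$. So $\mathbb C[Y]^H=Z_{\rm Fr}$, and $\mathbb C[\widetilde Y]^H=Z_{\rm Fr}\otimes_{Z_\partial^*}Z_\partial$. All three assertions follow. ∎

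The following was conjectured in [BFR2, Appendix E], where it is proved for $SL_2$.

**Corollary 6.2.** *Suppose the exponent $D$ of $P/Q$ is even. Let $\xi$ have order $Dl$, with $l\geq3$ odd. For $g\ge1$, the graph algebra $A_{g,b}$ has PI degree $(D/2)^gl^{g\dim G+bN}$, where $N$ is the number of positive roots.*

*Proof.* Here $\sigma=1$, $s=l^N$ and $s^2\tau=l^{\dim G}$, and we have just shown that the degree is $e$. The integer $m$ is the index in $P$ of $\{\lambda:2(\lambda,P)\subset\mathbb Z\}$. In simply laced types this is $|2(P/Q)|=D/2$. In types B and C it is $1=D/2$. ∎

## 7. Two finiteness results

Write $A_R$ and $\mathcal O_R$ for the algebras over $R$. The last step of the next proof follows [BG, §I.8].

**Lemma 7.1.** *The algebra $A_R$, and in particular $\mathcal O_R$, is left and right Noetherian. Every finitely generated $A_R$-module becomes free over $R[1/f]$ after inverting some nonzero $f\in R$.*

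*Proof.* Both properties lift from the associated graded algebra of an $\mathbb N$-filtration. Both hold, by the Gröbner basis argument, for an algebra generated by finitely many elements that commute up to units of $R$. We reach such an algebra in three steps. Let $h(\lambda)=\langle\lambda,2\rho^\vee\rangle$.

First filter by $\sum_i h(\lambda_i)$, where $\lambda_i$ is the highest weight on the $i$-th band. The associated graded algebra is a direct sum of tensor products of $2k$ dual Weyl modules. Its product is the shuffle braiding, followed on each leg by a Cartan surjection
$$\pi:\nabla(\lambda)\otimes\nabla(\lambda')\to\nabla(\lambda+\lambda').$$
Such a surjection is unique up to a unit.

Next filter by $\pm\sum_jj\,h(\beta_j)+C\sum_ih(\lambda_i)$, where $\beta_j$ is the weight on leg $j$. For large $C$ this is nonnegative. For the appropriate sign, only the leading terms of the shuffle braiding survive. The resulting algebra is generated by finitely many weight vectors, each coming from a fundamental weight on a single band.

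Generators from different bands now commute up to units. Let $x,y$ be generators from the same band, with total weights satisfying $h(x)\ge h(y)$. Since $\pi\circ c^{\pm1}$ is a unit multiple of $\pi$, a suitable choice of sign gives
$$xy=u\,yx+\sum r\,y'x'\qquad(u\in R^\times,\ r\in R).$$
Here $x',y'$ are generators with $h(x')+h(y')=h(x)+h(y)$ and $h(x')>h(x)$.

Give each generator $x$ the degree $C'-h(x)^2$, with $C'$ large. Every $y'x'$ then has smaller degree than $xy$. So in this third associated graded algebra, all generators commute up to units. ∎

Consider the following condition at $v=\xi$.

**(F)** *The trivial $\mathcal O$-module is a direct summand of an $\mathcal O$-module $N$ in $\mathcal C_0$ that has a finite resolution by direct summands of modules $\mathcal O\otimes V$, with $V\in\mathcal C_0$ good.*

**Proposition 7.2.** *For $SL_n$, condition (F) holds at every $\xi$. For any $G$, it holds at all but finitely many $\xi$.*

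*Proof for $SL_n$.* Let $\mathcal O_{(r)}$ be the span of the matrix coefficients of the $r$-th tensor power of the vector representation. It is good, being dual to a $q$-Schur algebra. Let $z$ be a central variable, and put
$$\mathcal B=\bigoplus_{r\ge0}\mathcal O_{(r)}z^r\subset\mathcal O[z^{\pm1}].$$

The algebra $\mathcal B$ is the image of the quantum matrix algebra under the exact monoidal functor that tensors the two legs. The two algebras therefore have isomorphic graded bar complexes. The quantum matrix algebra is a PBW Koszul algebra with the Hilbert series of a polynomial ring in $n^2$ variables. So this bar complex is exact in internal degrees greater than $n^2$.

Now consider the normalized bar resolution $\mathcal B\otimes(\mathcal B/\mathbb C)^{\otimes\bullet}$ of the module $\mathbb C_\varepsilon$ given by $fz^r\mapsto\varepsilon(f)$. Filter it by the total degree in the factors $\mathcal B/\mathbb C$. The graded pieces of degree greater than $n^2$ are exact, by the previous paragraph. So the part of degree at most $n^2$ is a finite resolution of $\mathbb C_\varepsilon$ by modules $\mathcal B\otimes V$ with $V$ good.

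We have $z^n\in\mathcal B$, and $\mathcal O[z^{\pm1}]$ is free over $\mathcal B[z^{-n}]$ on $1,z,\dots,z^{n-1}$. Hence it is flat over $\mathcal B$. Base change gives the required resolution of
$$N=\mathcal O[z^{\pm1}]\otimes_{\mathcal B}\mathbb C_\varepsilon=\mathbb C[z]/(z^n-1).$$
The summand $z=1$ is the trivial module.

*Proof for general $G$.* Work over $\Lambda=R_{(v-1)}$. There Weyl and dual Weyl modules coincide, and taking invariants is exact. By Lemma 7.1, the trivial module $\Lambda$ has a resolution by modules $P_i=\mathcal O\otimes V_i$, where each $V_i$ is a finite sum of dual Weyl modules. The $P_i$ are projective among equivariant $\mathcal O$-modules.

Let $\delta=\dim G$ and $\Omega=\ker(P_\delta\to P_{\delta-1})$. Let $E=\operatorname{Ext}^{\delta+1}(\Lambda,\Omega)$, computed among equivariant modules.

Each $\operatorname{Hom}_{\mathcal C}(V_i,\Omega)=(\Omega\otimes V_i^*)^U$ is Noetherian over $\mathcal O^U$. Indeed, a submodule $J$ is recovered as $(\mathcal OJ)^U$, and $\Omega\otimes V_i^*$ is Noetherian over $\mathcal O$. The central algebra $\mathcal O^U$ acts on $E$ by the counit. So $E$ is finite over $\Lambda$.

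On the other hand, $E/(v-1)E$ embeds in $\operatorname{Ext}^{\delta+1}_{\mathbb C[G]}(\mathbb C,\Omega/(v-1)\Omega)$, which is zero. By Nakayama's lemma $E=0$. Thus $\Omega$ splits off from $P_\delta$, and we obtain a finite resolution.

This resolution is defined over some $R[1/f]$. By Noetherianity it is exact there after enlarging $f$. A bounded exact complex of flat modules stays exact at every specialization. ∎

## 8. Closed surfaces

Let $g\ge2$ and $A=A_{g,0}$, and assume (F). Put
$$Y_0=\bar\mu^{-1}(1),\qquad M=A\otimes_{\mathcal O}\mathbb C=A/A\mu(I).$$
The scheme $Y_0$ is the quotient of $\operatorname{Hom}(\pi_1\Sigma,G^*)$ by the free action of $(Z^\flat)^{2g}$. So it is a normal irreducible complete intersection of codimension $\delta=\dim G$.

**Lemma 8.1.** *We have $\operatorname{Tor}_i^{\mathcal O}(A,\mathbb C)=0$ for $i>0$. The module $M$ is finite and torsion-free over $\mathbb C[Y_0]$.*

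*Proof.* The algebra $\mathcal O$ is flat over $\mathcal O^*$, the algebra $A$ is projective over $\mathbb C[Y]$, and $\bar\mu$ is flat along $Y_0$. Hence
$$\operatorname{Tor}_i^{\mathcal O}(A,L)=\operatorname{Tor}_i^{\mathcal O^*}(A,\mathbb C)=0\qquad(i>0).$$

For a Hopf algebra in a braided category, the tensor product of a free module with any module is free. Tensoring the resolution in (F) with a module therefore bounds, uniformly, the projective dimension of all $\mathcal O$-modules in $\mathcal C_0$.

The finite Hopf algebra $L$ has a one-dimensional object of left integrals [Ta]. One-dimensional objects of $\mathcal C$ are trivial. This gives an equivariant embedding of $L$-modules $\mathbb C\hookrightarrow L$. Put $N_j=(L/\mathbb C)^{\otimes j}$. There are exact sequences
$$0\to N_j\to L\otimes N_j\to N_{j+1}\to0,$$
whose middle terms are free over $L$. So for $i>0$ and large $r$,
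$$\operatorname{Tor}_i^{\mathcal O}(A,N_j)=\operatorname{Tor}^{\mathcal O}_{i+r}(A,N_{j+r})=0.$$

The case $j=0$ is the first assertion. The case $i=j=1$ shows that $M$ embeds in $A\otimes_{\mathcal O}L=A|_{Y_0}$, which is finite projective over $\mathbb C[Y_0]$. ∎

Taking invariants is not exact at a root of unity, so the next identification needs proof.

**Lemma 8.2.** *$\mathrm{Sk}_\xi(\Sigma_{g,0})=M^U$.*

*Proof.* For an equivariant $\mathcal O$-module $N$, let $C(N)=A\otimes\mathcal O^{\otimes\bullet}\otimes N$ be the bar complex. Consider the natural map
$$\theta_N:C(N)^U\to\mathbf R\!\operatorname{Hom}_{\mathcal C}(\mathbf 1,C(N)).$$

Take $N$ and its resolution $P_\bullet$ from (F). There are maps
$$C(N)\longleftarrow\operatorname{Tot}C(P_\bullet)\longrightarrow A\otimes_{\mathcal O}P_\bullet .$$
Both are quasi-isomorphisms, before and after taking invariants. For the first map, each term of $C(N)$ is being given a finite resolution by good modules. For the second, the augmented bar complex of $\mathcal O\otimes V$ is equivariantly contractible.

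The complex $A\otimes_{\mathcal O}P_\bullet$ is bounded and has good terms, so its invariants compute its derived invariants. Hence $\theta_N$ is a quasi-isomorphism. So is its direct summand $\theta_{\mathbb C}$.

By Lemma 8.1, $C(\mathbb C)$ is quasi-isomorphic to $M$. Therefore $H_0(C(\mathbb C)^U)=M^U$. The left side is the skein algebra, by Proposition 3.1. ∎

**Lemma 8.3.** *The rank of $M$ over $\mathbb C[Y_0]$ is $e^2/(s^2\tau)$.*

*Proof.* Write $A=A'\otimes A''$, with $A'=A_{1,0}$ and $A''=A_{g-1,0}$. Correspondingly write $Y=Y'\times Y''$ and $e=e'e''$.

The braided tensor product $\mathcal O\otimes A''$ is a right $\mathcal O$-module through $(\mathrm{id}\otimes\mu'')\Delta$. Put $\Psi=(\mathcal O\otimes A'')\otimes_{\mathcal O}\mathbb C$. By (A2),
$$M=A'\otimes_{\mathcal O}\Psi.$$

The right module $\mathcal O\otimes A''$ is free on $1\otimes A''$. Indeed, the action map $A''\otimes\mathcal O\to\mathcal O\otimes A''$ equals
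$$c\circ(\mathrm{act}\otimes\mathrm{id})\circ(\mathrm{id}\otimes c^{-1}\Delta).$$
This is invertible, because the inverse of the antipode is an antipode for $c^{-1}\Delta$. Thus $\Psi\cong A''$ as $\mathbb C[Y'']$-modules.

The left action of $\mathcal O^*$ on $\Psi$ is through the map $x''\mapsto\bar\mu''(x'')^{-1}$, since the ideal of its graph annihilates $\Psi$. So for $x=(x',x'')\in Y_0$ and $t=\bar\mu'(x')$,
$$M_x=A'_{x'}\otimes_{\mathcal O_t}\Psi_{x''},\qquad\dim\Psi_{x''}=e''^2.$$

By (6.1) for the once-punctured torus, $\mathbb C(Y')\otimes_{\mathcal O^*}\mathcal O$ is simple Artinian. So a finite direct sum of copies of the generic fiber of $A'$ is free over it. The same then holds for $A'_{x'}$ over $\mathcal O_t$, for all $x'$ in a dense open set. For these $x'$,
$$\dim M_x=e'^2e''^2/(s^2\tau).$$
Finally, $Y_0\to Y'$ is dominant, because $\bar\mu'$ and $\bar\mu''$ are dominant. ∎

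*Proof of Theorem A for $p=0$.* Condition (F) holds by Proposition 7.2. Let $K_0=\mathbb C(Y_0)$. The irreducible variety $Y_0$ contains the trivial representation. So by Lemma 4.3, $A_{K_0}=A\otimes_{Z_0}K_0$ is central simple of degree $e$ over $K_0$.

By (A2) and (4.1),
$$M^{\mathcal E}=\{y\in M:\mu(I)y=0\}=\operatorname{End}_A(M)^{\rm op}.$$
Hence $M^{\mathcal E}\otimes K_0=\operatorname{End}_{A_{K_0}}(M\otimes K_0)^{\rm op}$ is central simple over $K_0$. By Lemma 8.3 its degree is
$$\frac{\operatorname{rank}M}{e}=m^g(s^2\tau)^{g-1}.$$

By Lemma 8.1, $M^{\mathcal E}$ is finite and torsion-free over $\mathbb C[Y_0]$. The group $\pi_1\Sigma$ surjects onto a free group of rank two, so $Y_0$ contains a representation with Zariski dense image. Apply Lemma 6.1 with $V=\widetilde V=Y_0$ and $B=M^{\mathcal E}$.

By Lemma 8.2, $B^H=S$. Its center is $\mathbb C[Y_0]^H$. This is the image of $\mathbb C[Y]^H$, which is $Z_{\rm Fr}$. ∎

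The descent step in Lemma 6.1 also shows that $S$ spans $M^{\mathcal E}\otimes K_0$ over $K_0$. Therefore
$$M\otimes K_0\text{ is a simple }(A_{K_0},S)\text{-bimodule}.\tag{8.1}$$

## 9. Proof of Theorem B

In this section, subscripts $\xi$ and $1$ denote specializations of $v$. Let $A_R$ be the graph algebra for $(g,0)$. Put
$$M_R=A_R/A_R\mu(I),\qquad J=\bigcap_{j\geq0}(v-1)^jM_R,\qquad N=M_R/J.$$

We have $A_1=\mathbb C[G^{2g}]$ and $M_1=\mathbb C[\operatorname{Hom}(\pi_1\Sigma,G)]$. The latter is a domain and a complete intersection of codimension $\delta=\dim G$. So the $R$-free bar complex $A_R\otimes\mathcal O_R^{\otimes\bullet}$ has no higher homology at $v=1$. It follows that $M_R$ has no $(v-1)$-torsion.

The module $N$ is $R$-torsion-free. For $v-1$ this follows from the previous paragraph. For $v-\xi$ with $\xi\neq1$, it holds because $v-\xi$ is invertible modulo $(v-1)^j$. Also $N_1=M_1$.

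**Claim.** *$J$ is a torsion $R$-module.*

Put $E^i=\operatorname{Ext}^i_{A_R}(N,A_R)$. By Lemma 7.1 these are finitely generated right $A_R$-modules. For every $\xi$ there are exact sequences
$$0\to E^i/(v-\xi)E^i\to\operatorname{Ext}^i_{A_\xi}(N_\xi,A_\xi)\to\ker(v-\xi\mid E^{i+1})\to0.\tag{9.1}$$

At $\xi=1$ the middle term is nonzero exactly when $i=\delta$. So $v-1$ is injective on $E^\delta$ and surjective on $E^{\delta+1}$. A surjective endomorphism of a Noetherian module is injective, so (9.1) gives $E^\delta/(v-1)E^\delta\neq0$. Thus $v-1$ is injective but not surjective on $E^\delta$. Consequently $E^\delta$ is not $R$-torsion.

Suppose $J$ is not $R$-torsion either. By Lemma 7.1 and Proposition 7.2, we can choose a root of unity $\xi$ of odd order with $\ell>d$ such that (F) holds, $J_\xi\ne0$, and $E^\delta/(v-\xi)E^\delta\ne0$. Here $\sigma=1$.

Since $N$ is flat over $R$, the module $J_\xi$ embeds in $M_\xi$. It is a left $A_\xi$-submodule and is stable under right multiplication by $A_R^U$. The algebra $A_R^U$ surjects onto $A_\xi^U$, and hence onto $S$. By Lemma 8.1 and (8.1), $J_\xi\otimes K_0=M_\xi\otimes K_0$.

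So $N_\xi$ is supported on a proper closed subset of $Y_0$, which has codimension greater than $\delta$ in $Y$. Its annihilator in $Z_0$ therefore contains a regular sequence of length $\delta+1$. This sequence is central and regular in $A_\xi$, which is projective over $Z_0$. Hence $\operatorname{Ext}^\delta_{A_\xi}(N_\xi,A_\xi)=0$. This contradicts (9.1) and proves the claim.

Now localize at $\Lambda=R_{(v-1)}$. Since $J$ is torsion and has no $(v-1)$-torsion, $J_\Lambda=0$. So $M_\Lambda$ is torsion-free and $(v-1)$-adically separated. The same is true of the algebra $S_\Lambda=M_\Lambda^U$.

Taking invariants is exact over $\Lambda$. Hence
$$S_\Lambda/(v-1)S_\Lambda=\mathbb C[\operatorname{Hom}(\pi_1\Sigma,G)]^G,$$
which is a domain. Every nonzero element of $S_\Lambda$ is a power of $v-1$ times an element with nonzero reduction. So $S_\Lambda$ is a domain. By Proposition 3.1, the skein algebra over $\mathbb C(v)$ is its localization $S_\Lambda\otimes_\Lambda\mathbb C(v)$. ∎
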